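\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title[Edge-colouring dense graphs]{Edge-colouring dense graphs: a proof of the overfull conjecture for large graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The overfull conjecture of Chetwynd and Hilton asserts that a graph on $n$ vertices with maximum degree $\Delta>n/3$ has chromatic index $\Delta$, unless some odd set of vertices spans too many edges to be covered by $\Delta$ matchings. We prove the conjecture for all large $n$. More strongly, we show that $\Delta\ge(1/4+\eps)n$ suffices, and that the constant $1/4$ is best possible. Consequently the chromatic index of such graphs can be computed in polynomial time. We also obtain a short proof of the $1$-factorization conjecture for large graphs. The argument combines Hamilton decompositions of robust expanders with a theorem on circuit decompositions of planar Eulerian multigraphs.
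\end{abstract}
\maketitle

\section{Introduction}

\subsection{The overfull conjecture}
The chromatic index $\chi'(G)$ of a graph $G$ is the least number of matchings into which its edges can be partitioned. By Vizing's theorem it equals $\Delta(G)$ or $\Delta(G)+1$, and Holyer~\cite{Holyer} showed that it is NP-complete to decide which. There is one obvious reason for needing the extra colour. A subgraph $H$ of $G$ is \emph{overfull} if $e(H)>\Delta(G)\lfloor |H|/2\rfloor$, and such a subgraph cannot be covered by $\Delta(G)$ matchings. In 1986, Chetwynd and Hilton~\cite{CH86} conjectured that for graphs on $n$ vertices with $\Delta(G)>n/3$ there is no other reason. This is one of the central problems in edge-colouring (see~\cite{SSTF}). We prove it for all large graphs.

\begin{theorem}\label{overfull}
There exists $n_0$ such that a graph $G$ on $n\ge n_0$ vertices with $\Delta(G)>n/3$ satisfies $\chi'(G)=\Delta(G)$ if and only if it has no overfull subgraph.
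\end{theorem}

The best known special case is the $1$-factorization conjecture, which concerns regular graphs of even order and degree at least $2\lceil n/4\rceil-1$. Perkovi\'c and Reed~\cite{PR} proved an approximate version. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} proved it for large $n$, building on the Hamilton decomposition theorem with which K\"uhn and Osthus~\cite{KO} settled Kelly's conjecture for large tournaments.

The overfull conjecture was also known for $\Delta(G)\ge n-3$ (Chetwynd and Hilton~\cite{CH89}). For large $n$, it was known for dense quasirandom graphs of even order (Glock, K\"uhn and Osthus~\cite{GKO}), for graphs of even order and minimum degree at least $(1+\eps)n/2$ (Plantholt and Shan~\cite{PS}), and when $\Delta(G)$ is sufficiently close to $n$ (Shan~\cite{Shan}). The closest earlier work is that of Chen, McDonald and Shan~\cite{CMS}, who also approach the conjecture through robust expansion and the theorem of K\"uhn and Osthus. As far as we know, no earlier result covers all large graphs with $\Delta(G)\ge n/2$.

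\subsection{The threshold for large graphs}
The bound $n/3$ in the conjecture comes from the Petersen graph with one vertex deleted. It turns out that this example does not reflect the behaviour of large graphs. Our main result is the following strengthening of Theorem~\ref{overfull}.

\begin{theorem}\label{main}
For every $\eps>0$ there exists $n_0$ such that the following holds. Suppose that
\begin{itemize}
\item[(i)] $G$ is a graph on $n\ge n_0$ vertices with $\Delta(G)\ge(1/4+\eps)n$;
\item[(ii)] $G$ has no overfull subgraph.
\end{itemize}
Then $\chi'(G)=\Delta(G)$.
\end{theorem}

A variant of a construction of Meredith~\cite{Meredith} shows that the constant $1/4$ cannot be reduced.

\begin{prop}\label{sharp}
For every odd $\Delta\ge3$ there is a graph on $4\Delta+5$ vertices with maximum degree $\Delta$ and chromatic index $\Delta+1$ which has no overfull subgraph.
\end{prop}

\subsection{Further applications}

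\subsubsection{Computing the chromatic index}
Overfull subgraphs can be detected in polynomial time by the minimum odd cut algorithm of Padberg and Rao~\cite{PadRao}. So Theorem~\ref{main} has the following consequence.

\begin{cor}
For every fixed $\eps>0$, the chromatic index of graphs on $n$ vertices with maximum degree at least $(1/4+\eps)n$ can be computed in polynomial time.
\end{cor}

\subsubsection{$1$-factorizations}
We do not use the results of~\cite{CKLOT}. The second part of the next corollary therefore gives a new and much shorter route from~\cite{KO,KOII} to the $1$-factorization conjecture for large graphs.

\begin{cor}\label{factor}
Let $\eps>0$ and let $n$ be even and sufficiently large. A $D$-regular graph on $n$ vertices with $D\ge(1/4+\eps)n$ has a $1$-factorization if and only if at least $D$ edges leave every odd set of vertices. In particular, it has one if $D\ge2\lceil n/4\rceil-1$.
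\end{cor}

\subsubsection{Critical graphs}
A connected graph $G$ is \emph{critical} if $\chi'(G)=\Delta(G)+1$ and the deletion of any edge lowers the chromatic index. For large dense graphs, the next result confirms the just overfull conjecture and Vizing's conjectures on the average degree and the independence number of critical graphs (see~\cite{SSTF}).

\begin{cor}\label{critical}
Let $\eps>0$ and let $G$ be a sufficiently large critical graph on $n$ vertices with maximum degree $\Delta\ge(1/4+\eps)n$. Then $n$ is odd and $e(G)=\Delta(n-1)/2+1$. In particular, $e(G)\ge((\Delta-1)n+3)/2$, and every independent set has fewer than $n/2$ vertices.
\end{cor}

\section{A brief outline of the argument}

\subsection{The general approach}
We take a minimal counterexample $G$ and make it $\Delta$-regular by attaching a large new set of vertices. The resulting graph $G^*$ splits into a few components, each of which is an expander or a bipartite expander, together with a sparse set $F$ of remaining edges. One component contains all the new vertices. Each of the others uses at least about $\Delta$ vertices of $G$. So there are at most four components.

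We first colour $F$, and then extend the colouring into each component. For this to be possible, every colour must leave an even number of vertices uncovered in every component. In a bipartite component it must also leave equally many uncovered on both sides. The second condition turns out to be easy to achieve once the first one holds.

\subsection{The main steps}
By minimality, $F$ has a colouring in which at most two colours have the wrong parities. To repair them, we produce many colours which look alike, and record how a few other colours differ from these in an Eulerian multigraph whose vertices are the components. A circuit of this multigraph can be inserted into a colour without changing its parities, provided that it avoids certain forbidden pairs of edges. The multigraph has at most four vertices, so it is planar, and a theorem of Fleischner and Frank~\cite{FF} decomposes it into such circuits. The absence of overfull subgraphs gives precisely the cut condition of that theorem. Their theorem fails for $K_5$, which is obtained from the Petersen graph by contracting a perfect matching. This is the source of the constant $1/4$.

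To extend the colouring into a component, we colour almost all of its edges and complete most of the colours along short alternating paths, in the spirit of~\cite{PR}. The remaining colours are obtained from the Hamilton decomposition theorem, which does not let us prescribe the vertices that a colour has to avoid. We therefore arrange beforehand that, for these colours, all such vertices lie in one of two small sets. A localization of a similar kind is applied to the exceptional edges in~\cite{KO}.

Section~\ref{tools} lists the results we quote. Sections~\ref{expanders} and~\ref{extending} deal with a single component. In Section~\ref{structure} we construct $G^*$ and its components. Section~\ref{recolouring} contains three recolouring lemmas, and Section~\ref{parity} the parity step. Theorem~\ref{main} is proved in Section~\ref{proof}, and the remaining statements in Section~\ref{rest}.

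\section{Notation and tools}\label{tools}

Graphs are simple unless they are called multigraphs. For vertex sets $S,T$, which may overlap, $e(S,T)$ is the number of adjacent pairs $(x,y)\in S\times T$. The set of edges with exactly one end in $Y$ is denoted by $\partial Y$. A \emph{colouring} is a proper edge-colouring with colours from $[\Delta]=\{1,\dots,\Delta\}$. A colour \emph{covers} the ends of its edges and \emph{misses} all other vertices.

We write $x\ll y$ if $x$ is positive and sufficiently small in terms of $y$. Constants hidden in $O(\cdot)$ are absolute. We ignore rounding where it plays no role. We use the theorems of Hall and K\H{o}nig, the inequalities of Chernoff and Chebyshev, and the sunflower lemma~\cite{ER} in their standard forms.

A graph on $n$ vertices is a \emph{robust $(\nu,\tau)$-expander} if, for every vertex set $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ neighbours in $S$. Part~(i) of the next result is due to K\"uhn, Osthus and Treglown~\cite{KOT}. Part~(ii) is the undirected version~\cite{KOII} of the main theorem of~\cite{KO}.

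\begin{theorem}\label{ham}
For every $\alpha>0$ there exists $\tau>0$ such that the following holds for all $\nu>0$ and all sufficiently large $n$. Let $H$ be a robust $(\nu,\tau)$-expander on $n$ vertices with minimum degree at least $\alpha n$.
\begin{itemize}
\item[(i)] $H$ has a Hamilton cycle.
\item[(ii)] If $H$ is regular of even degree, then it decomposes into Hamilton cycles.
\end{itemize}
\end{theorem}

\begin{theorem}[Kahn~\cite{Kahn}]\label{kahn}
Let $\theta>0$ and let $D$ be sufficiently large. If every edge of a graph of maximum degree at most $D$ has a list of at least $(1+\theta)D$ colours, then the edges can be properly coloured from their lists.
\end{theorem}

\begin{theorem}[Fleischner and Frank~\cite{FF}]\label{ff}
Let $\Gamma$ be a loopless planar multigraph in which all degrees are even. At each vertex, let some disjoint sets of incident edges be given, and call these sets \emph{parts}. Suppose that $|P\cap\partial J|\le|\partial J|/2$ for every part $P$ and every $J\subseteq V(\Gamma)$. Then $E(\Gamma)$ can be partitioned into circuits, each of which contains at most one edge of every part.
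\end{theorem}

\section{Expanders}\label{expanders}

We treat bipartite and non-bipartite expanders together. In this section and the next, a graph $H$ on a set $U$ comes with two \emph{sides} $A$ and $B$. Either $A=B=U$ (the \emph{plain} case), or $A,B$ is a bipartition of $H$. A set $X\subseteq U$ is \emph{balanced} if $|X|$ is even in the plain case, and if $|X\cap A|=|X\cap B|$ in the bipartite case. We call $a:=|A|$ the \emph{side size}. We say that $H$ is a \emph{$\gamma$-expander} if $U$ is balanced and
\[
e(S,T)\ge\gamma a\min\{|S|,|T|\}
\]
for all $S\subseteq A$ and $T\subseteq B$ with $|S|+|T|\ge(1-\gamma)a$. Such a graph has minimum degree at least $\gamma a$.

\begin{lemma}\label{basic}
Suppose that $1/a\ll\gamma,p\le1$, and let $H$ be a $\gamma$-expander with side size~$a$.
\begin{itemize}
\item[(i)] Deleting a balanced set of at most $\gamma a/4$ vertices, and at most $\gamma a/4$ edges at each vertex, leaves a $\gamma/2$-expander.
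\item[(ii)] $H$ has a perfect matching. If $H$ is regular of even degree, then it decomposes into perfect matchings.
\item[(iii)] If $s\le\gamma a/4$ and $D_1,\dots,D_s$ are balanced sets of size at most $\gamma a/4$, then the graphs $H-D_1,\dots,H-D_s$ have pairwise edge-disjoint perfect matchings.
\item[(iv)] If the edges of $H$ are retained independently, each with probability at least $p$, then with probability $1-o(1)$ the result is a $p\gamma/8$-expander.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), the new side size $a'$ satisfies $(1-\gamma/2)a'\ge(1-\gamma)a$, and $e(S,T)$ drops by at most $(\gamma a/4)\min\{|S|,|T|\}$.

In the bipartite case, (ii) follows from the theorems of Hall and K\H{o}nig. In the plain case, let $\tau\le1/2$ and $\nu:=\gamma\tau/4$. Given $S$ with $\tau a\le|S|\le(1-\tau)a$, let $T$ be the set of vertices with fewer than $\nu a$ neighbours in $S$. If $|T|>a-|S|-\nu a$, then $|T|\ge\tau a/2$ and $\nu a^2>e(S,T)\ge\gamma\tau a^2/2$, which is false. So $H$ is a robust $(\nu,\tau)$-expander for every such $\tau$. As $a$ is even, (ii) follows from Theorem~\ref{ham}.

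For (iii), choose the matchings in turn, using (i) and (ii).

For (iv), with probability $1-o(1)$ all degrees remain at least $p\gamma a/2$. This deals with pairs $S,T$ in which one set has size at most $p\gamma a/8$, as the other set then omits at most $p\gamma a/4$ vertices of its side. The remaining pairs are handled by Chernoff's inequality and a union bound.
\end{proof}

Random vertex subsets inherit robust expansion (see~\cite[Lemma~14.3]{GGKLO} and~\cite{DeBiasio}). We include the usual sampling argument for the form that we need.

\begin{lemma}\label{inherit}
Suppose that $1/a\ll\sigma,\gamma'$ and $\gamma'\ll\gamma$. Let $H$ be a $\gamma$-expander with side size $a$, and let $W_0$ contain each vertex independently with probability $\sigma$. With probability $1-o(1)$, $H[W]$ is a $\gamma'$-expander for every balanced set $W$ which differs from $W_0$ in at most $a^{2/3}$ vertices.
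\end{lemma}

\begin{proof}
Choose $\gamma'\ll1/h\ll\lambda\ll\gamma$. For $\mathbf{x}\in A^h$, let $T_{\mathbf x}$ be the set of vertices of $B$ with no neighbour in $\mathbf x$. Let $S_{\mathbf x}$ be the set of vertices of $A$ with at most $2\lambda a$ neighbours in $T_{\mathbf x}$. With probability $1-o(1)$, each set $X$ of the form $A$, $B$, $N(u)$, $S_{\mathbf x}$, $T_{\mathbf x}$ or $N(u)\cap T_{\mathbf x}$ satisfies $|X\cap W|=\sigma|X|\pm2a^{2/3}$ for all $W$ as in the statement.

Let $a':=|W\cap A|$, and suppose that $S,T\subseteq W$ violate the definition of a $\gamma'$-expander. Since $H[W]$ has minimum degree at least $\gamma a'/2$, we have $|S|,|T|\ge\gamma a'/8$. Choose $\mathbf x\in S^h$ uniformly at random. Then
\[
\mathbb E|T\setminus T_{\mathbf x}|\le\frac{h\,e(S,T)}{|S|}\le\frac{8h\gamma'a'}{\gamma},\qquad
\mathbb E\,e(S,T_{\mathbf x}\cap W)\le\frac{(a')^2}{h},
\]
where the second bound uses $z(1-z)^h\le1/h$ for $z\in[0,1]$. So for some $\mathbf x$ we have $|T\setminus T_{\mathbf x}|\le\lambda a'$ and $e(S,T_{\mathbf x}\cap W)\le(\lambda a')^2$. Every vertex of $S\setminus S_{\mathbf x}$ has at least $\lambda a'$ neighbours in $T_{\mathbf x}\cap W$, so $|S\setminus S_{\mathbf x}|\le\lambda a'$ as well. It follows that $|S_{\mathbf x}|,|T_{\mathbf x}|\ge\gamma a/10$ and $|S_{\mathbf x}|+|T_{\mathbf x}|\ge(1-\gamma)a$. But $e(S_{\mathbf x},T_{\mathbf x})\le2\lambda a^2$, contradicting the expansion of $H$.
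\end{proof}

\begin{lemma}\label{augment}
Suppose that $1/a\ll\beta$. Let $L$ be a $\beta$-expander with side size $a$. Let $M$ be a matching between its sides, edge-disjoint from $L$, which covers all but at most $\beta a/4$ vertices. Then any distinct uncovered vertices $u\in A$ and $v\in B$ are joined by a path of length at most $8/\beta$ whose edges lie alternately in $L$ and $M$.
\end{lemma}

\begin{proof}
The graph $L':=L[V(M)]$ is a $\beta/2$-expander. Let $a'$ be its side size. Let $S_1$ be the set of $M$-partners of neighbours of $u$, so $|S_1|\ge\beta a/2$. Let $S_{j+1}$ be the set of $M$-partners of those vertices of $L'$ which have at least $\sqrt a$ neighbours in $S_j$. Applying the expansion of $L'$ to $S_j$ and the remaining vertices of the opposite side gives $|S_{j+1}|\ge\min\{a',|S_j|+\beta a'/2\}$. So $S_j=A\cap V(M)$ for some $j\le2/\beta+1$.

Now build the path backwards, starting with a neighbour of $v$ in $S_j$. From a vertex of $S_i$ with $i\ge2$, pass to its partner and then to a neighbour in $S_{i-1}$. There are at least $\sqrt a$ choices for this neighbour, so we can avoid the edges of $M$ already used. The partner of the final vertex in $S_1$ is adjacent to $u$.
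\end{proof}

\section{Extending a colouring into an expander}\label{extending}

In the following lemma, $D_c$ should be thought of as the set of vertices at which the colour $c$ has already been used. Its proof relies on a greedy observation: a loopless multigraph with $m$ edges and maximum degree $d$ can be split into $s$ matchings of size at most $k$ whenever $s>2d+m/k$.

\begin{lemma}\label{extend}
Suppose that $1/a\ll\theta\ll t/a\ll\sigma\ll\gamma$, where $t$ is even. Let $H$ be a $\gamma$-expander on $U$ with side size $a$. Let $D_1,\dots,D_\Delta\subseteq U$ be balanced sets which satisfy the following conditions.
\begin{itemize}
\item[(a)] Each $D_c$ has size at most $\theta a$. Each vertex $v$ lies in at most $\theta a$ of these sets, and $d_H(v)=|\{c:v\notin D_c\}|$.
\item[(b)] There are disjoint balanced sets $W_1,W_2\subseteq U$ and disjoint sets $I_1,I_2$ of $t$ colours such that, for $g=1,2$, we have $\sigma a/2\le|W_g|\le4\sigma a$, the graph $H[W_g]$ is a $\gamma$-expander, and $D_c\subseteq W_g$ for all $c\in I_g$.
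\end{itemize}
Then $H$ decomposes into matchings $M_1,\dots,M_\Delta$ with $V(M_c)=U\setminus D_c$.
\end{lemma}

\begin{proof}
Choose $\theta\ll\xi\ll p\ll t/a$. Put $\beta:=p\gamma/16$, $W:=W_1\cup W_2$ and $U^\circ:=U\setminus W$. Colours outside $I_1\cup I_2$ are called \emph{ordinary}. In Steps~1--3 we only set aside $O(\sigma a)$ edges at each vertex. So by Lemma~\ref{basic}(i), the unused edges form a $\gamma/2$-expander on each of $U$, $U\setminus W_1$, $U\setminus W_2$ and $U^\circ$ throughout these steps.

\step{Step 1. Starting the colours in $I_1\cup I_2$.}
By Lemma~\ref{basic}(iii), we can give each $c\in I_g$ a perfect matching of $H[W_g]-D_c$. This colour now needs only a perfect matching on $U\setminus W_g$.

\step{Step 2. Removing the edges between $W_1$ and $W_2$.}
Take $2|W|$ ordinary colours. Use them to colour the edges between $W_1$ and $W_2$ greedily, so that edges of colour $c$ avoid $D_c$. By Lemma~\ref{basic}(iii), we can complete each of these colours to a matching $M_c$ as required. Let $H'$ be the graph of uncoloured edges.

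\step{Step 3. The reservoir.}
Independently give each edge of $H'$ the label $1$ with probability $p$, the label $2$ with probability $p$, and otherwise no label. Let $P_g$ be the graph on $U\setminus W_g$ formed by the edges with label $g$. Every edge of $H'$ avoids $W_1$ or $W_2$. So by Lemma~\ref{basic}(iv), we may assume that $P_g$, $P_g[U^\circ]$ and $P_1\cup P_2$ are $\beta$-expanders, and that $\Delta(P_g)\le2pa$.

Split $P_g$ into $t$ matchings of size at most $\gamma a/20$. Use Lemma~\ref{basic}(iii) to complete these to perfect matchings on $U\setminus W_g$ with unused edges. This gives edge-disjoint graphs $R_1\supseteq P_1$ and $R_2\supseteq P_2$ in $H'$ such that $R_g$ is $t$-regular on $U\setminus W_g$. Their union $L_0$ is a $\beta$-expander, with degree $t$ on $W$ and degree $2t$ on $U^\circ$.

\step{Step 4. An approximate colouring.}
Let $\Delta'$ be the number of ordinary colours not yet used. The degree of $v$ in $H'':=H'\setminus L_0$ is the number of these colours $c$ with $v\notin D_c$. Give each edge $uv$ of $H''$ a list consisting of those colours $c$ with $u,v\notin D_c$, together with $3\theta a$ dummy colours which are the same for all edges. The lists have size at least $\Delta'+\theta a\ge(1+\theta/2)\Delta'$. Apply Theorem~\ref{kahn}, and then uncolour the edges with dummy colours.

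Say that $v$ is a \emph{defect} of an ordinary colour $c$ if $v\notin D_c$ and $c$ misses $v$. Each vertex is a defect of at most $3\theta a$ colours. So at most $6\sqrt\theta a$ colours have more than $\sqrt\theta a$ defects. Uncolour the edges of these colours, and give each such $c$ a perfect matching of $L_0-D_c$ instead, using Lemma~\ref{basic}(iii).

\step{Step 5. Completing the ordinary colours.}
The defects of each colour form a balanced set. We remove them two at a time by switching along an alternating path, whose new edges are edges of $L_0$ not used before. At most $3\theta a^2$ paths are needed, and each will have length at most $16/\beta$. Call a vertex \emph{full} once it has been an inner vertex of $\sqrt\theta a$ paths. We never use a full vertex as an inner vertex.

At any time there are $O(\sqrt\theta a/\beta)$ full vertices, and each vertex has lost $O(\sqrt\theta a)$ edges of $L_0$. So the unused edges of $L_0$ form a $\beta/2$-expander. The next path is given by Lemma~\ref{augment}, where $M$ consists of those edges of the colour in question which have no full end.

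\step{Step 6. Splitting the leftover.}
All ordinary colours are now complete. Let $L$ be the graph of uncoloured edges. It has the same degrees as $L_0$, and it has no edges between $W_1$ and $W_2$. It differs from $L_0$ in at most $d:=\theta^{1/3}a$ edges at each vertex.

Let $R$ be the graph on $U\setminus W_1$ formed by $R_1\cap L$ and all edges of $L$ which meet $W_2$. The vertices of $W_2$ have degree $t$ in $R$, and each $v\in U^\circ$ has degree $t+r(v)$ for some $r(v)$ with $|r(v)|\le d$. Since $W_2$ and $U^\circ$ are balanced, the sum of the $r(v)$ is even in the plain case, and is the same on both sides in the bipartite case. Hence there is a loopless multigraph on $U^\circ$, respecting the sides, in which $v$ has degree $2d+r(v)$. Split it into $s:=\xi a$ matchings of size at most $\beta a/40$.

Apply Lemma~\ref{basic}(iii) to the $\beta/2$-expander $(P_2\cap L)[U^\circ]$ and the vertex sets of these matchings. This gives a subgraph in which $v$ has degree $s-2d-r(v)$. Add this subgraph to $R$. Then delete from $R$ the union of $s-2d$ edge-disjoint perfect matchings of $(P_1\cap L)[U^\circ]$.

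The resulting graph $R_1'$ is $t$-regular on $U\setminus W_1$, and so $R_2':=L\setminus R_1'$ is $t$-regular on $U\setminus W_2$. Each $R'_g$ contains all but at most $d+s$ edges of $P_g$ at each vertex, so it is a $\beta/2$-expander. By Lemma~\ref{basic}(ii) it decomposes into $t$ perfect matchings. These complete the colours in $I_g$.
\end{proof}

\section{A regular supergraph and its components}\label{structure}

From now until the end of Section~\ref{proof}, we assume that $1/n\ll\eps\ll1$ and $(1/4+\eps)n\le\Delta<n$. We let $G$ be a graph on $n$ vertices with maximum degree at most $\Delta$ such that
\begin{equation}\label{odd}
e(G[Y])\le\Delta(|Y|-1)/2\quad\text{for all odd sets }Y\subseteq V(G).
\end{equation}
We also assume that $G$ has no colouring, but that $G-e_0$ has one for some edge $e_0$.

\begin{lemma}\label{super}
There is a $\Delta$-regular graph $G^*\supseteq G$ on a set $V^*=V(G)\cup Q$ with $|Q|=21n$ which has the following properties.
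\begin{itemize}
\item[(G1)] Every vertex of $Q$ has at least $0.9\Delta$ neighbours in $Q$. There is a cyclic ordering of $Q$ in which any two vertices at distance between $2$ and $\Delta/3$ are adjacent.
\item[(G2)] The edges other than $e_0$ which meet $V(G)$ have a colouring in which each of the colours $3,\dots,\Delta$ covers $V(G)$, and each end of $e_0$ is missed by $1$ or by $2$.
\item[(G3)] $|\partial Y|\ge\Delta$ for every odd set $Y\subseteq V^*$ with $|Y\cap Q|\le\Delta/10$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $e_0=uv$ and take a colouring of $G-e_0$. No colour misses both $u$ and $v$, so we may assume that $1$ misses $u$ and $2$ misses $v$. Form a bipartite multigraph between $V(G)$ and the colours, with an edge $wc$ whenever $c$ misses $w$, except for the pairs $(u,1)$ and $(v,2)$. Then identify the two vertices $1$ and $2$. This multigraph has maximum degree at most $2n$. So by K\H{o}nig's theorem it splits into $21n$ matchings, indexed by $Q$, and by switching along alternating paths we may assume that their sizes differ by at most one.

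If $wc$ lies in the matching indexed by $q$, join $w$ to $q$ by an edge of colour $c$. Now all vertices of $G$ have degree $\Delta$, and (G2) holds. Each $q\in Q$ has at most $\Delta/10$ edges, and at most one of them has colour $1$ or $2$.

The numbers of edges still needed at the vertices of $Q$ take at most two consecutive values, and their sum is even. Order $Q$ cyclically so that equal values are consecutive, and let $k$ be the least even number which is at least both values. Take the $(k/2)$th power of the resulting cycle. The excess degrees lie in $\{0,1\}$ or in $\{1,2\}$, and an even number of them are odd. So they can be removed by deleting suitable edges of the cycle itself. This gives $G^*$ and (G1).

Now let $Y$ be as in (G3). If $Y\cap Q=\emptyset$, then $|\partial Y|\ge\Delta$ by~\eqref{odd}. If $|Y\cap Q|\ge2$, then (G1) gives $|\partial Y|\ge1.6\Delta$. So let $Y=Y_0\cup\{q\}$, where $Y_0\subseteq V(G)$ is even, and suppose that $q$ has $m$ neighbours in $Y_0$. Each colour $c\ge3$ occurs an even number of times in $\partial Y_0$. The $m$ edges from $q$ to $Y_0$ have distinct colours, and all but at most one of these colours are at least $3$. Hence $|\partial Y_0|\ge2m-1$. As $|\partial Y_0|$ is even, we obtain $|\partial Y|=|\partial Y_0|+\Delta-2m\ge\Delta$.
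\end{proof}

Consider a partition of $V^*$ into \emph{classes}, with an involution $X\mapsto\bar X$ on the classes. The sets $X\cup\bar X$ are called \emph{components}. A component is \emph{plain} if $X=\bar X$ and \emph{bipartite} otherwise, and its sides are $X$ and $\bar X$. An edge is \emph{regular} if it joins some class $X$ to $\bar X$, and \emph{irregular} otherwise.

The next lemma is a variant of the robust partition theorem of K\"uhn, Lo, Osthus and Staden~\cite{KLOS}. The gap between $\rho$ and $\gamma$ may be prescribed in advance. The pair $(\rho,\gamma)$ is then taken from a finite list which does not depend on $G$ or $n$.

\begin{lemma}\label{partition}
There are constants with $1/n\ll\rho\ll\gamma\ll\eps$, a partition as above into at most four classes, and a set $Z\subseteq V^*$ with $|Z|\le\rho n$ such that the following hold.
\begin{itemize}
\item[(P1)] $Q$ is contained in a plain component.
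\item[(P2)] Every vertex has at least $\Delta/5$ regular edges, and every vertex outside $Z$ has at most $\rho n$ irregular edges.
\item[(P3)] For each component $U$, the regular edges inside $U\setminus Z$ form a $\gamma$-expander $H_U$ with side size at least $n/8$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following observation repeatedly. Let $\zeta\ll1$, and suppose that both $\Delta|Y|-e(Y,Y')$ and $\Delta|Y'|-e(Y,Y')$ are $O(\zeta n^2)$. Then $|Y|$ and $|Y'|$ differ by $O(\zeta n)$. Moreover, as $e(Y,Y')\le|Y||Y'|$, either both sizes are at most $\sqrt\zeta n$ or both are at least $\Delta-O(\sqrt\zeta n)$.

Call a partition a \emph{$\zeta$-partition} if all its classes have size at least $\Delta/2$ and at most $\zeta n^2$ edges are irregular. Such a partition has at most $176$ classes. Choose
\[
1/n\ll\rho_1\ll\gamma_1\ll\rho_2\ll\gamma_2\ll\dots\ll\rho_{177}\ll\eps.
\]
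Let $j$ be maximal such that there is a $\rho_j$-partition with at least $j$ classes, and fix such a partition. The trivial partition shows that $j$ exists.

\step{Claim.} \emph{If $S\subseteq X$ and $T\subseteq\bar X$ satisfy $|S|,|T|\ge\Delta/4$ and $|S|+|T|\ge|X|-\gamma_jn$, then $e(S,T)\ge\gamma_jn^2$.}
\smallskip

Suppose not, and let $N:=\bar X\setminus T$. Then $e(S,N)\ge\Delta|S|-O(\gamma_jn^2)$ and $|N|\le|S|+2\gamma_jn$. Since $G^*$ is regular, for all but $O(\gamma_jn^2)$ adjacent pairs $(x,y)\in X\times\bar X$ we have $x\in S$ if and only if $y\in N$. Also $|X\setminus S|\ge\Delta/5$.

If $X\ne\bar X$, replace these two classes by the pairs $(S,N)$ and $(X\setminus S,T)$. If $X=\bar X$, replace it by the two plain components $S\cap N$ and $X\setminus(S\cup N)$ and the pair $(S\setminus N,N\setminus S)$. There are now $O(\gamma_jn^2)$ irregular edges. By the observation, in each new component either the classes have size at most $\sqrt{\gamma_j}n$ or they have size at least $\Delta/2$. Both $S$ and $X\setminus S$ contain a class of the second kind. Merging the small classes into a large one gives a $\rho_{j+1}$-partition with at least $j+1$ classes. This contradiction proves the claim.

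\smallskip
Put $\rho:=\rho_j^{1/3}$. Consider $\Delta/3$ consecutive vertices of $Q$. If classes $X$ and $X'$, possibly equal, each contain $\rho n$ of them, then (G1) gives more than $\rho_jn^2$ edges between $X$ and $X'$, so $X'=\bar X$. Hence all but $O(\rho n)$ of these vertices lie in a single plain component. Considering overlapping intervals, we find a plain component $U_0$ which contains all but $O(\rho n)$ vertices of $Q$. Every other class contains at least $\Delta-O(\rho n)>n/4$ vertices of $G$. So there are at most four classes.

Call a vertex \emph{bad} if it has more than $\sqrt{\rho_j}n$ irregular edges. There are at most $2\sqrt{\rho_j}n$ bad vertices. Move each of them to $\bar X$, where $X$ is a class in which it has at least $\Delta/4$ neighbours, choosing $X=U_0$ for the vertices of $Q$. Every vertex of $Q$ has at least $0.8\Delta$ neighbours in $U_0$, so those which are not bad lie in $U_0$ already. Let $Z$ consist of the bad vertices and $O(\sqrt{\rho_j}n)$ further vertices, chosen so that $U\setminus Z$ is balanced for each component $U$. Then (P1) and (P2) hold.

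Finally, (P3) holds with $\gamma:=\gamma_j/1000$. Indeed, $H_U$ has minimum degree at least $\Delta-2\rho n$, which deals with all pairs $S,T$ in which one set has size at most $\Delta/3$. The claim deals with the other pairs.
\end{proof}

Note that there is at most one bipartite component, and that if there is one, then there are at most two other components.

\section{Recolouring}\label{recolouring}

We fix further constants, with $t$ an even integer, such that
\[
1/n\ll\rho\ll\theta\ll t/n\ll\eta\ll\delta\ll\sigma\ll\gamma'\ll\gamma,
\]
and we put $C:=\lceil22/\delta\rceil$. Let $F$ be the set of all edges of $G^*$ which are irregular or have both ends in $Z$. Then
\begin{equation}\label{Fdeg}
d_F(v)\le\Delta-\delta n\ \text{ for all }v,\qquad d_F(v)\le2\rho n\ \text{ for all }v\notin Z.
\end{equation}
In particular, $|F|\le45\rho n^2$. In Section~\ref{proof} we will move some vertices of $Z$ to other classes and redefine $F$ accordingly. The lemmas of this section remain true as long as~\eqref{Fdeg} holds.

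Consider a colouring of some of the edges of $F$. The \emph{parities} of a colour are the parities of the numbers of vertices that it misses in the various components. A colour is \emph{valid} if all these numbers are even. An \emph{$ij$-path} is a connected component, with at least one edge, of the edges coloured $i$ or $j$ which is a path. \emph{Switching} it means exchanging $i$ and $j$ on it. This changes the sets covered by $i$ and by $j$ only at the two ends of the path.

Two $ij$-paths are \emph{alike} if their ends lie in the same pair of components of our partition. Switching two such paths preserves all parities. Among any eleven $ij$-paths, two are alike.

\begin{lemma}\label{clean}
Consider a colouring of some edges of $F$, and a set $\cC$ of at least $\Delta-2$ colours. The edges with colours in $\cC$ can be recoloured with colours from $\cC$, preserving all parities, so that each colour in $\cC$ has at most $\theta n$ edges and $\eta n$ of them have at most $C$ edges.
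\end{lemma}

\begin{proof}
If $i\in\cC$ has at least eleven more edges than $j\in\cC$, then there are eleven $ij$-paths with more edges of colour $i$ than of colour $j$. Switching two of them which are alike brings the two sizes closer. So we may assume that all colours in $\cC$ have at most $\theta n$ edges.

Fix a set $I\subseteq\cC$ of $\eta n$ colours, and suppose that $i\in I$ has more than $C$ edges. Call a colour \emph{available} if it lies in $\cC\setminus I$ and has at most $\theta n-2$ edges. All but at most $2\eta n$ colours are available. Write each edge of colour $i$ as $xx'$, where $x\in Z$ if the edge meets $Z$. An available colour $j$ \emph{suits} $xx'$ if it misses $x$ and one of the following holds:
\begin{itemize}
\item $j$ misses $x'$;
\item $x'\in Z$, and $j$ joins $x'$ to a vertex outside $Z$ which is missed by $i$.
\end{itemize}
By~\eqref{Fdeg}, at least $\delta n-2\eta n-2\theta n-2\rho n\ge\delta n/2$ colours suit $xx'$. So some $j$ suits eleven edges of colour $i$. Each of these lies on its own $ij$-path, which has one or two edges. Switch two of these paths which are alike.

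The colour $j$ still has at most $\theta n$ edges, and $i$ has gained none. Give weight $2$ to the vertices of $Z$ and weight $1$ to all others. Then the weight covered by $i$ has decreased, and the other colours in $I$ are unchanged. So the process ends with all colours in $I$ having at most $C$ edges.
\end{proof}

\begin{lemma}\label{hall}
A colouring of $F$ in which each colour has at most $4\theta n$ edges can be extended to all edges meeting $Z$.

Suppose in addition that $I_1,I_2$ are disjoint sets of $t$ colours, and that $W_1,W_2\subseteq V^*\setminus Z$ are such that every $z\in Z$ has at least $\sigma\delta n/2$ regular edges into each $W_g$. Then we can ensure that each new edge with a colour in $I_g$ has an end in $W_g$.
\end{lemma}

\begin{proof}
Treat the vertices $z\in Z$ in turn. Throughout, each colour covers at most $10\theta n$ vertices, and each vertex outside $Z$ has at most $3\rho n$ coloured edges. The uncoloured edges at $z$ lead to vertices outside $Z$. There are at least $\delta n$ of them, and equally many colours miss $z$.

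First assign the missing colours in $I_g$ greedily to edges into $W_g$. Then consider the bipartite graph between the remaining edges $zy$ and the remaining colours $c$, in which $zy$ is joined to $c$ if $c$ misses $y$. Each vertex of this graph is joined to more than half of the opposite side. So it has a perfect matching by Hall's theorem.
\end{proof}

Suppose that there is a bipartite component with sides $A$ and $B$, and put $b:=|A|-|B|$. By (P3), $|b|\le\rho n$. The \emph{sign} $s(c)$ of a colour $c$ is the number of vertices that it covers in $A$ minus the number that it covers in $B$. A valid colour satisfies $s(c)\equiv b\pmod2$. Every edge outside $F$ which meets $A\cup B$ joins $A$ to $B$. So in any colouring of $F$,
\begin{equation}\label{signsum}
\sum_{c\in[\Delta]}s(c)=b\Delta.
\end{equation}

\begin{lemma}\label{balance}
A colouring of $F$ in which all colours are valid can be changed into one in which all colours are valid and have sign $b$. Colours which already have sign $b$ are not altered, and each colour $c$ gains at most $|s(c)-b|$ edges.
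\end{lemma}

\begin{proof}
If some sign differs from $b$, then by~\eqref{signsum} there are colours with $s(i)\ge b+2$ and $s(j)\le b-2$. Define the \emph{value} of an $ij$-path to be the amount by which switching it lowers $s(i)$, and so raises $s(j)$. Each end in $A\cup B$ contributes $1$ or $-1$ to the value, and the values add up to $s(i)-s(j)\ge4$.

If some path has value $2$, then both its ends lie in $A\cup B$, and we switch it. Otherwise at least four paths have value $1$, and each of these has exactly one end in $A\cup B$. As there are at most two other components, two of these paths are alike, and we switch both. In either case the parities are preserved, $s(i)$ and $s(j)$ move towards $b$ by $2$, and each of the two colours gains at most two edges. Repeating this proves the lemma.
\end{proof}

\section{The parity step}\label{parity}

The following lemma is the heart of the proof. In this section, $F$ refers to the partition given by Lemma~\ref{partition}.

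\begin{lemma}\label{valid}
$F$ has a colouring in which every colour is valid.
\end{lemma}

\begin{proof}
Restrict the colouring in (G2) to $F$. Any edges of $F$ inside $Q$ have both ends in $Z$, and by (G1) we can colour them greedily with colours from $\{3,\dots,\Delta\}$. Now only $e_0$ can be uncoloured. Every colour $c\ge3$ is valid. Indeed, in a component contained in $V(G)$, the vertices missed by $c$ are paired up by edges of colour $c$ outside $F$. The parity in the remaining component is then correct because $|V^*|$ is even.

Apply Lemma~\ref{clean} to the colours $3,\dots,\Delta$. For a set $K$ of colours containing $K_0:=\{1,2\}$, let $F_K$ consist of the edges of $F$ with a colour in $K$, together with $e_0$ if $e_0\in F$. Write $d_K(v)$ for the degree of $v$ in $F_K$. Then $d_K(v)\le|K|$ by (G2). For each component $U$ we have $\sum_{v\in U}d_F(v)\equiv\Delta|U|\pmod 2$. Since the colours outside $K$ are valid, it follows that
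\begin{equation}\label{Kpar}
\sum_{v\in U}d_K(v)\equiv|K||U|\pmod2.
\end{equation}

\step{Step 1. Colours which look alike.}
There are $\eta n$ valid colours with at most $C$ edges. Apply the sunflower lemma to the sets that they cover, discard the boundedly many colours with an edge inside the kernel, and use the pigeonhole principle. This gives a set $\cS\subseteq\{3,\dots,\Delta\}$ of $400C$ colours, a set $X_0$ of at most $2C$ vertices and a number $\ell\le C$ with the following properties.
\begin{itemize}
\item Each colour in $\cS$ covers $X_0$. Each vertex outside $X_0$ is covered by at most one colour in $\cS$.
\item The edges of each $c\in\cS$ can be listed as $f_{c,1},\dots,f_{c,\ell}$. We call $k$ the \emph{kind} of $f_{c,k}$. For each $k$ there are components $U_k$ and $U_k'$, possibly equal, such that every edge of kind $k$ joins $U_k$ to $U_k'$.
\item Either all edges of kind $k$ avoid $X_0$, or they all have the same end $x_k\in X_0\cap U_k$ and their other ends lie outside $X_0$. In the second case we call $k$ \emph{pinned}.
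\end{itemize}
Each vertex of $X_0$ equals $x_k$ for exactly one $k$. Since the colours in $\cS$ are valid,
\begin{equation}\label{Spar}
\text{each component $U$ occurs $|U|$ times modulo $2$ in }U_1,U_1',\dots,U_\ell,U_\ell'.
\end{equation}

\step{Step 2. An Eulerian multigraph.}
Put $\pi(x_k):=U'_k$ for pinned $k$. For $v\notin X_0$, let $\pi(v)$ be the component containing $v$. Given $K\supseteq K_0$, we define a multigraph $\Gamma_K$, possibly with loops, whose vertices are the components.
\begin{itemize}
\item Each $uv\in F_K$ gives a \emph{real} edge between $\pi(u)$ and $\pi(v)$.
\item For each $k$ there are \emph{virtual} edges of kind $k$ between $U_k$ and $U_k'$. Their number is $|K|-d_K(x_k)$ if $k$ is pinned, and $|K|$ otherwise.
\end{itemize}
Modulo $2$, the degree of $U$ in $\Gamma_K$ is $\sum_{v\in U}d_K(v)$ plus $|K|$ times the number of occurrences of $U$ in the list in~\eqref{Spar}. So all degrees are even by~\eqref{Kpar}.

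For $v\notin X_0$, let $P_v$ be the set of real edges arising from edges at $v$. This is a part at $\pi(v)$. For each $k$, let $P_k$ consist of the virtual edges of kind $k$ and, if $k$ is pinned, the real edges arising from edges at $x_k$. This is a part at $U_k'$, and $|P_k|=|K|$. Apart from loops, the parts at each vertex of $\Gamma_K$ are disjoint.

\step{Step 3. The cut condition.}
For a set $J$ of components and a part $P$, let
\[
\phi_K(J,P):=|\partial J|-2|P\cap\partial J|,
\]
evaluated in $\Gamma_K$. This number is even. Adding a colour $c$ to $K$ adds to $\Gamma_K$ a multigraph which depends only on $c$. It has even degrees and contains at most one edge of each part. So $\phi_K(J,P)$ increases by a non-negative even number which does not depend on $K$.

In $\Gamma_{K_0}$ every part has at most two edges. Hence $\phi_{K_0}(J,P)$ is negative only if $\partial J$ consists of exactly two edges, both in $P$, and then it equals $-2$. There are at most $32$ such pairs $(J,P)$.

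\step{Claim.} \emph{If $\phi_{K_0}(J,P)<0$, then $\phi_{[\Delta]}(J,P)\ge0$.}
\smallskip

Given $Y\subseteq V^*$, call a vertex \emph{displaced} if it lies in exactly one of $Y$ and $\bigcup J$. Put
\[
w(Y):=|F\cap\partial Y|+\sum_{v\text{ displaced}}(\Delta-d_F(v)).
\]
Every edge in $\partial Y\setminus F$ has a displaced end, so $w(Y)\ge|\partial Y|$. If $Y$ is odd and at most $2C+1$ vertices are displaced, then by (P1) we can apply (G3) to $Y$ or to its complement. This gives $w(Y)\ge\Delta$.

Now take $Y:=\{v:\pi(v)\in J\}$. Let $m$ be the number of unpinned $k$ for which $J$ contains exactly one of $U_k$ and $U_k'$. In $\Gamma_{[\Delta]}$ we have $|\partial J|=w(Y)+m\Delta$, and~\eqref{Spar} shows that $|Y|\equiv m\pmod2$. Recall that $\partial J\subseteq P$ in $\Gamma_{K_0}$.

If $P=P_k$ for an unpinned $k$, then $m=1$. So $Y$ is odd, and $\phi_{[\Delta]}(J,P)=w(Y)-\Delta\ge0$. Otherwise $m=0$, and $P$ is the part belonging to a vertex $v$, where possibly $v=x_k$. The set $Y':=Y\triangle\{v\}$ is odd, and
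\[
w(Y')=w(Y)+\Delta-2|P\cap\partial J|,
\]
where $P$ and $\partial J$ are taken in $\Gamma_{[\Delta]}$. So $\phi_{[\Delta]}(J,P)=w(Y')-\Delta\ge0$. This proves the claim.

\smallskip
Thus for each pair with $\phi_{K_0}(J,P)<0$, there is a colour whose addition raises this number by at least $2$. Adding one such colour for each pair gives a set $K$ with $|K|\le34$ and $\phi_K(J,P)\ge0$ for all $J$ and $P$.

Since $\Gamma_K$ has at most four vertices, it is planar. We regard each loop as a circuit, and apply Theorem~\ref{ff} to the other edges. This partitions $E(\Gamma_K)$ into circuits, each containing at most one edge of every part. The real edges of each circuit correspond to a matching in $F_K$ with at most four edges.

\step{Step 4. Recolouring.}
Uncolour the edges of $F_K$. Assign to each circuit a colour in $\cS\setminus K$ so that the following hold.
\begin{itemize}
\item The at most $34C$ circuits which meet some $P_k$ receive distinct colours.
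\item Circuits whose matchings share a vertex receive distinct colours.
\item The colour of a circuit misses all vertices of its matching outside $X_0$.
\end{itemize}
This can be done greedily, as at most $34C+8\cdot34+8<|\cS\setminus K|$ colours are excluded at any time.

If a circuit receives the colour $c$, then uncolour $f_{c,k}$ for every $k$ such that the circuit meets $P_k$, and give the colour $c$ to the matching of the circuit. If this matching covers $x_k$, then $f_{c,k}$ has been uncoloured. So the colouring remains proper.

The colour $c$ also remains valid. To see this, count modulo $2$ the ends, in each component, of the edges that $c$ gains or loses. A virtual edge of kind $k$ has its ends in the same components as $f_{c,k}$. An end $x_k$ of a real edge contributes $U_k$, and together with the two ends of $f_{c,k}$ it contributes $U_k'=\pi(x_k)$. So the count in a component equals its degree in the circuit, which is even.

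Since $|P_k|=|K|$, exactly $|K|$ edges of each kind are now uncoloured, and all other edges of $F$ are coloured. Give each colour in $K$ one uncoloured edge of each kind. Edges of different kinds are disjoint by Step~1, so the colouring is proper. The colours in $K$ are valid by~\eqref{Spar}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

We may assume that $\eps$ is small. Suppose that the theorem fails for a large graph of maximum degree $\Delta$, and let $G$ be an edge-minimal spanning subgraph which has no colouring. Then $G$ satisfies the assumptions of Section~\ref{structure}. We obtain a contradiction by colouring $G^*$. By Lemmas~\ref{valid} and~\ref{clean}, $F$ has a colouring in which every colour is valid and has at most $\theta n$ edges.

\step{Step 1. Adjusting the bipartite component.}
If there is no bipartite component, we omit this step and all later references to signs. Otherwise, name its sides so that $b=|A|-|B|\ge0$. Use Lemma~\ref{hall} to colour all edges meeting $Z$. The new edges are regular, so the colours remain valid. As long as $b\ge2$, make one of the following moves if possible.
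\begin{itemize}
\item If a vertex outside $B$ has at least $2\delta n$ neighbours in $A$, move it to $B$.
\item If a vertex of $A$ has at least $2\delta n$ neighbours in a class $X\notin\{A,B\}$, move it to $X$.
\end{itemize}
Each move lowers $b$ by $1$ or $2$, and by (P2) only vertices of $Z$ are moved. So the graphs $H_U$ do not change, and~\eqref{Fdeg} holds for the new set $F$. All edges of the new $F$ are coloured. As every colour covers $Z$, the colours are still valid. They remain valid when we uncolour all edges outside $F$.

Call an edge \emph{positive} if it has an end in $A$ and no end in $B$. Since no further move is possible,
\begin{equation}\label{posdeg}
\text{if $b\ge2$, then every vertex lies in at most $6\delta n$ positive edges.}
\end{equation}

\step{Step 2. Choosing the sets $W_g$ and $I_g$.}
Apply Lemma~\ref{clean} again. Now all colours have at most $\theta n$ edges, and there is a set $I$ of $\eta n$ colours with at most $C$ edges. If $b<2C$, we apply Lemma~\ref{balance} at once. After this all colours have sign $b$ and at most $4\theta n$ edges, and those in $I$ have at most $5C$ edges.

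If $b\ge2C$, we prepare to raise the signs of some colours in $I$. A \emph{unit} is either an edge inside $A$, or a pair of edges of the same colour which join $A$ to the same plain component. Giving a unit a new colour preserves all parities and raises the sign of the new colour by $2$. Each colour in $I$ has sign at most $2C\le b$. So by~\eqref{signsum}, the positive edges with colours outside $I$ have at least $b(\Delta-\eta n)$ ends in $A$. All but at most two of these edges in each colour can be grouped into units. Thus we can fix a family of at least $bn/16$ edge-disjoint units with colours outside $I$.

In all cases, place each vertex outside $Z$ independently into $W_1$ with probability $\sigma$, into $W_2$ with probability $\sigma$, and otherwise into neither. A colour or a unit \emph{fits} $W_g$ if all vertices outside $Z$ which it covers lie in $W_g$. A colour in $I$ fits $W_g$ with probability at least $\sigma^{10C}$. By~\eqref{Fdeg}, it shares a vertex outside $Z$ with at most $20C\rho n$ other colours. A unit fits $W_g$ with probability at least $\sigma^4$. By~\eqref{posdeg}, it shares a vertex with at most $24\delta n$ other units.

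Hence by Chebyshev's inequality, Chernoff's inequality and Lemma~\ref{inherit}, we can choose $W_1,W_2$ and then add a few vertices to them, keeping them disjoint, so that the following hold for $g=1,2$.
\begin{itemize}
\item At least $2t$ colours in $I$ fit $W_g$. If $b\ge2C$, then at least $\sigma^4bn/32$ of our units fit $W_g$.
\item Every $z\in Z$ has at least $\sigma\delta n/2$ regular edges into $W_g$.
\item For each component $U$, the set $W_g\cap U$ is balanced and induces a $\gamma'$-expander in $H_U$. Its size lies between $\sigma a/2$ and $4\sigma a$, where $a$ is the side size of $H_U$.
\end{itemize}
Choose disjoint sets $I_1,I_2\subseteq I$ of $t$ colours such that the colours in $I_g$ fit $W_g$.

\step{Step 3. Correcting the signs when $b\ge2C$.}
Each $c\in I_g$ needs $(b-s(c))/2\le b$ units in order to reach the sign $b$. We give it units which fit $W_g$ and avoid the vertices that it covers, one at a time. The colour never covers more than $5b$ vertices, so by~\eqref{posdeg} it meets at most $30\delta bn$ units. At most $2tb$ units are used altogether. Since $30\delta bn+2tb<\sigma^4bn/32$, a suitable unit is always available.

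Now apply Lemma~\ref{balance}, which does not alter the colours in $I_1\cup I_2$. Again each colour has at most $4\theta n$ edges afterwards.

\step{Step 4. Completing the colouring.}
All colours are now valid and have sign $b$. So each of them misses a balanced set in every component. Use Lemma~\ref{hall} to colour all edges meeting $Z$, in such a way that the colours in $I_g$ still fit $W_g$. The new edges are regular, so the missed sets remain balanced. The uncoloured edges are exactly those of the graphs $H_U$.

Fix a component $U$, and let $D_c$ be the set of vertices of $U\setminus Z$ covered by $c$. Both $U\setminus Z$ and $U\setminus(Z\cup D_c)$ are balanced, and hence so is $D_c$. Moreover $|D_c|\le10\theta n$, and each vertex lies in at most $3\rho n$ of these sets. Therefore Lemma~\ref{extend} applies to $H_U$, with $\sqrt\theta$, $\gamma'$ and $W_g\cap U$ in place of $\theta$, $\gamma$ and $W_g$. It extends the colouring to $H_U$.

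Doing this for every component gives a colouring of $G^*$, and thus of $G$. This contradiction proves Theorem~\ref{main}, and with it Theorem~\ref{overfull}.\qed

\section{Proofs of Proposition~\ref{sharp} and the corollaries}\label{rest}

\begin{proof}[Proof of Proposition~\ref{sharp}]
The Petersen graph has six perfect matchings $M_0,\dots,M_5$. Every edge lies in exactly two of them, and any two of them share exactly one edge. Let $P$ be the $\Delta$-regular multigraph obtained by giving each edge of $M_0$ multiplicity $\Delta-2$. If a colouring of $P$ used $M_i$ exactly $m_i$ times, then $m_i+m_j=1$ for all $1\le i<j\le5$, which is impossible. So $P$ has no colouring.

Choose one end of each edge of $M_0$. Replace each of four of the chosen vertices by a copy of $K_\Delta$, attaching its $\Delta$ edges to distinct vertices of the copy. Call the result $P'$, and let $G$ be obtained from $P'$ by deleting the fifth chosen vertex $v$. Then $G$ is simple, has $4\Delta+5$ vertices and has maximum degree $\Delta$.

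Suppose that $G$ has a colouring. Since $\Delta$ is odd, every colour occurs on the $\Delta$ edges of $P'$ leaving each clique which is not adjacent to $v$. More generally, every colour misses at least one vertex of $G$, as $|G|$ is odd. The degrees in $G$ fall short of $\Delta$ by $\Delta$ in total, so every colour misses exactly one vertex, and the colouring extends to $P'$. Now every colour occurs exactly once among the edges leaving each clique. Contracting the cliques gives a colouring of $P$, a contradiction. So $\chi'(G)=\Delta+1$.

Next, choose a random perfect matching of $P'$ as follows. With probability $1-3/\Delta$ take $M_0$, and otherwise take one of $M_0,\dots,M_5$ uniformly. Choose uniformly among parallel edges, and complete the matching inside each clique uniformly. Every edge of $P'$ is chosen with probability $1/\Delta$. Hence every set $Y$ spans at most $\Delta\lfloor|Y|/2\rfloor$ edges, and $G$ has no overfull subgraph.
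\end{proof}

\begin{proof}[Proof of Corollary~\ref{factor}]
In a $D$-regular graph, an odd set $Y$ spans an overfull subgraph if and only if $|\partial Y|<D$. So the first statement follows from Theorem~\ref{main}. For the second, it suffices to consider odd sets with $|Y|\le n/2$. The bound on $D$ then gives $|Y|\le D$, so $|\partial Y|\ge|Y|(D-|Y|+1)\ge D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{critical}]
By Theorem~\ref{main}, $G$ has an overfull subgraph. As $G$ is critical, this subgraph is $G$ itself. So $n$ is odd and $e(G)>\Delta(n-1)/2$. Deleting an edge leaves a graph with a colouring, so $e(G)=\Delta(n-1)/2+1$. Since $n\ge\Delta+1$, this is at least $((\Delta-1)n+3)/2$. Finally, an independent set of size $(n+1)/2$ would force $e(G)\le\Delta(n-1)/2$.
\end{proof}

\end{document}
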